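\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Nilpotence and stability in the $K$-theory\\ of arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the higher $K$-groups of a regular scheme of finite type
over the integers form a nilpotent ideal, and the same for homotopy
$K$-theory of singular schemes. In particular, the analog of Nishida's
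theorem holds for the $K$-theory of every field and every regular
noetherian scheme. We also prove that, away from the prime $2$, the general
linear groups of an infinite field satisfy homological stability with slope
larger than one as soon as its Milnor $K$-ring vanishes in large degrees.
This applies to all infinite fields of finite transcendence degree in
positive characteristic, and with finite coefficients in characteristic zero.
\end{abstract}

\section{Introduction}
Let $X$ be a separated scheme of finite type over a finite field or a number
ring, and let $\Z^c(n)$ be Bloch's complex of cycles of dimension $n$. For
$n\leq 0$, Geisser's descent and duality theorems \cite{geisser} relate
$\Z^c/m(n)$ to \'etale cohomology with compact support. They give no
information on $\Z^c(n)\otimes\Q$, which is not even known to be bounded.
For $X$ regular of dimension $d$, the conjectures of Beilinson, Soul\'e and
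Parshin (see \cite{kahn}) predict that the groups
$$H_{2d-i}(X,\Z^c(d-w))\otimes\Q=H^i(X,\Q(w)),\qquad w>0,$$
vanish outside a range $0<i\leq c$ which is independent of $w$. If so, every
product of more than $c$ classes of positive weight is zero. Our main result
is that this consequence holds unconditionally, and that in $K$-theory it
holds integrally: there is an integer $N=N(X)$ such that
\begin{equation}\label{main}
\Big(\bigoplus_{j>0}K_j(X)\Big)^N=0 .
\end{equation}
For singular $X$ the same is true in homotopy $K$-theory, with the groups of
negative degree included (Theorem \ref{nilpotence}). Passing to the limit,
every element of positive degree in the $K$-theory of a regular noetherian
scheme is nilpotent. For the stable homotopy groups of spheres this is
Nishida's theorem \cite{nishida}.

If $X$ is smooth and projective over a finite field or a number field, then
\eqref{main} tensored with $\Q$ can be deduced from Voisin's vanishing theorem
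for modified diagonals \cite{voisin}. The principle behind her theorem, that a
finite cover multiplies the cup length by a bounded factor, is due in topology
to Berstein and Edmonds \cite{be}. We use it in the form of the identity
by which Fleischmann, Fogarty and Benson prove Noether's bound in invariant
theory \cite{fleischmann,fogarty}. What has to be added for \eqref{main} is
the treatment of open, singular and arithmetic schemes, and a bound on the
torsion which is uniform in the prime, including $2$ at the real places.

Our second result shows that nilpotence has additive consequences. For an
infinite field $F$, Suslin \cite{suslin} and Nesterenko--Suslin \cite{ns} proved
\begin{equation}\label{ns}
H_j(\GL_n(F),\GL_{n-1}(F);\Z)=
\begin{cases}0& j<n,\\ K_n^M(F)& j=n.\end{cases}
\end{equation}
Let $\Lambda$ be a field of characteristic different from $2$. We show that
if $K_N^M(F)\otimes\Lambda=0$ for some $N\geq 6$, then
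\begin{equation}\label{slope}
H_j(\GL_n(F),\GL_{n-1}(F);\Lambda)=0\qquad\text{for }
j\leq \Big(1+\frac1{N+3}\Big)n-1 .
\end{equation}
In view of \eqref{ns}, there is a stable range of slope larger than one if and
only if $K_*^M(F)\otimes\Lambda$ vanishes in large degrees. If $F$ has
transcendence degree $d\geq1$ over $\F_p$, we obtain
$$H_j(\GL_n(F),\GL_{n-1}(F);\Z[\tfrac12])=0\qquad\text{for }
j\leq\Big(1+\frac1{2\cdot 3^d+4}\Big)n-2 .$$
There is a similar range for function fields of curves over number fields, and,
with $\F_\ell$-coefficients for odd $\ell$, for every field of finite
transcendence degree over $\Q$. The closest earlier results are those of
Galatius, Kupers and Randal-Williams \cite{gkrw}, who obtained larger slopes in
two cases: with rational coefficients if $K_2(F)\otimes\Q=0$, and with finite
coefficients if $F$ is algebraically closed. Our proof rests on their vanishing
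theorem for $E_\infty$-cells.

These results fall short of the conjectures which motivate them. We do not
prove that $\Z^c(n)$ is bounded, and our exponent $N(X)$ does not depend only
on the dimension. Rational stability with slope larger than one remains open
here for fields of transcendence degree at least two over $\Q$.

The proof of \eqref{main} runs as follows. Nilpotence can be checked on the
strata of a stratification. A small enough stratum is, up to finite covers,
a punctured affine line over a scheme of smaller dimension, so that rationally
we are reduced to the theorems of Quillen and Borel. A long product is therefore
torsion. Over a finitely generated field, each further factor raises the
cohomological degree of a torsion class in the motivic spectral sequence, and
classes of large degree are multiples of $\{-1\}^4=0$. To prove \eqref{slope},
we kill the stabilization class in the $E_\infty$-algebra of chains on the groups
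$\GL_n(F)$. The diagonal of the resulting algebra is a quotient of Milnor
$K$-theory, and we bound the lines parallel to the diagonal one at a time by
means of the bar construction.

Elements of graded rings are always homogeneous, and $A_\Q$ stands for
$A\otimes\Q$. An \emph{arithmetic scheme} is a scheme of finite type over $\Z$
or over $\Q$.

\section{The augmentation ideal}
Let $KH$ be Weibel's homotopy $K$-theory \cite{weibel}. It agrees with
$K$-theory on regular noetherian schemes, does not see nilpotents, and takes
filtered limits of quasi-compact quasi-separated schemes with affine transition
maps to colimits. On noetherian schemes of finite dimension it is represented
in the stable motivic homotopy category by a ring spectrum $KGL$ which is
compatible with base change \cite{cisinski}.

We write $I(X)$ for the kernel of the rank map $KH_*(X)\to H^0(X,\Z)$. It consists
of the groups $KH_j(X)$ for $j\neq0$, and of the classes in $KH_0(X)$ which
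vanish at all residue fields.

\begin{lemma}\label{glue}
Let $X$ be noetherian of finite dimension $d$.

a) Let $i:Z\to X$ be a closed embedding with open complement $j:U\to X$. If
$x,y\in KH_*(X)$ satisfy $x|_U=0$ and $y|_Z=0$, then $xy=0$.

b) If $x_0,\dots,x_d\in KH_*(X)$ vanish at all residue fields of $X$, then
$x_0\cdots x_d=0$.
\end{lemma}

\begin{proof}
a) Regard $x$ and $y$ as maps from the unit $\mathbf 1$ to shifts of $KGL$. By the
localization triangle $j_!\mathbf 1\to\mathbf 1\to i_*\mathbf 1$, the map $x$
factors through $i_*\mathbf 1$. Hence $xy$ factors through
$\mathrm{id}_{i_*\mathbf 1}\otimes y$, which is $i_*i^*y=0$ by the projection
formula.

b) By continuity, $x_d$ vanishes on a dense open subscheme. Its complement $Z$
has smaller dimension, so $x_0\cdots x_{d-1}$ vanishes on $Z$ by induction, and
a) applies.
\end{proof}

The next lemma is the identity of Fleischmann, Fogarty and Benson.

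\begin{lemma}\label{benson}
Let a finite group $G$ act on a graded-commutative $\Q$-algebra $B$, and let $J$
be a $G$-stable homogeneous ideal. Then $J^{|G|}$ is contained in the ideal
generated by the elements $\sum_{g\in G}gu$ with $u\in J$.
\end{lemma}

\begin{proof}
Order $G$, and take elements $u_h\in J$ indexed by $h\in G$. For every $g$ we have
$\prod_h(gh\,u_h-u_h)=0$, because the factor with $h=g^{-1}$ is zero. Expanding
and summing over $g$ gives
$$\sum_{T\subseteq G}\pm\Big(\sum_{g\in G}g\prod_{h\in T}hu_h\Big)
\prod_{h\notin T}u_h=0 .$$
The term $T=\emptyset$ is $\pm|G|\prod_hu_h$, and all other terms lie in the
stated ideal.
\end{proof}

\section{Finite covers}
We call a scheme $X$ \emph{good} if $I(X)_\Q$ is a nilpotent ideal.

\begin{lemma}\label{perm}
Let $B$ and $Y$ be connected, regular, affine arithmetic schemes.

a) If $f:Y\to B$ is finite, flat and surjective, and $Y$ is good, then $B$ is good.

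b) If $f:Y\to B$ is finite and \'etale, and $B$ is good, then $Y$ is good.

c) Let $a_1,\dots,a_r$ be functions on $B$ whose differences are units, and let
$U\subset\A^1_B$ be the complement of the sections $t=a_i$. If $B$ is good, then
$U$ is good.
\end{lemma}

\begin{proof}
a) The composition $f_*f^*$ is multiplication by the class of $f_*\mathcal O_Y$.
This class is the sum of a positive integer and an element of $K_0(B)$ which is
nilpotent by Lemma \ref{glue}b). Hence $f^*$ is rationally injective.

b) By a) we may replace $Y$ by a Galois closure, say with group $G$. For
$u\in I(Y)$ we have $\sum_ggu=f^*f_*u\in f^*I(B)$. If $I(B)_\Q^N=0$, then
Lemma \ref{benson} gives $I(Y)_\Q^{N|G|}=0$.

c) Let $u_i\in K_1(U)$ be the class of $t-a_i$, and consider the localization
sequence
$$K_j(B)=K_j(\A^1_B)\to K_j(U)\xrightarrow{\ \partial\ }
\bigoplus_{i=1}^rK_{j-1}(B).$$
For $b\in K_{j-1}(B)$, the $i$th component of $\partial(u_ib)$ is $\pm b$ and the
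others vanish. Thus $1,u_1,\dots,u_r$ generate $K_*(U)$ as a $K_*(B)$-module, and
$I(U)$ is generated as an ideal by $I(B)$ and the $u_i$. Since $2u_i^2=0$, the
equality $I(B)_\Q^N=0$ implies $I(U)_\Q^{N+r}=0$.
\end{proof}

\begin{proposition}\label{rational}
Every arithmetic scheme is good.
\end{proposition}

\begin{proof}
By Lemma \ref{glue}a) and noetherian induction, it is enough to show that every
integral arithmetic scheme $X$ has a non-empty open subscheme which is regular,
affine and good. We argue by induction on the transcendence degree of its
function field $F$ over the prime field.

If this is zero, then $X$ has an open subscheme $\Spec R$, where $R$ is a finite
field, a number field, or a ring of $S$-integers. The class group of $R$ is
finite, and $K_{2j}(R)$ is torsion for $j>0$ by Quillen \cite{quillen}, Borel
\cite{borel} and localization. So $I(\Spec R)_\Q$ lies in odd degrees, and its
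square is zero.

Otherwise, as the prime field is perfect, $F$ is a finite separable extension of
$F_0(t)$, with $F_0$ finitely generated of smaller transcendence degree. Spreading
out, we find an integral regular affine arithmetic scheme $B$ with function field
$F_0$, a monic polynomial $P\in\mathcal O(B)[t]$, and an open subscheme
$X^\circ\subseteq X$ which is finite and \'etale over $\A^1_B-V(P)$. The polynomial
$P$ splits over a finite separable extension $F_1$ of $F_0^{1/q}$, where $q$ is a
power of the characteristic, or $q=1$ in characteristic zero. After shrinking $B$,
the extensions $F_0\subseteq F_0^{1/q}\subseteq F_1$ come from maps
$$B_1\xrightarrow{\ e\ }B\xrightarrow{\ \varphi\ }B,$$
where $\varphi$ is the $q$th power map, which is finite and flat, and $e$ is finite
and \'etale. We may also assume that the distinct roots of $P$ are functions on
$B_1$ whose differences are units. All this remains true if $B$ is shrunk
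further, so by induction we may assume that $B$ is good.

By Lemma \ref{perm}b) the scheme $B_1$ is good, and by c) so is
$U=\A^1_{B_1}-V(P)$. Let $Y$ be a connected component of $X^\circ\times_BB_1$. It is
finite and \'etale over $U$, hence good by b). It is finite, flat and surjective
over $X^\circ$, so $X^\circ$ is good by a).
\end{proof}

\section{The main theorem}

\begin{theorem}\label{nilpotence}
For every arithmetic scheme $X$, the ideal $I(X)\subset KH_*(X)$ is nilpotent.
More precisely, if $X$ has dimension $d$ and $I(X)_\Q^{N}=0$, then
$I(X)^{(d+1)(N+d+7)}=0$.
\end{theorem}

To control the torsion we use the motivic filtration
$\cdots\to K^{(1)}\to K^{(0)}=K(F)$ on the $K$-theory spectrum of a field
\cite{fs,levine}. It satisfies
$$\pi_j(K^{(w)}/K^{(w+1)})=H^{2w-j}(F,\Z(w)),\qquad \pi_jK^{(w)}=0\ \text{ for }j<w,$$
and there are compatible pairings $K^{(w)}\wedge K^{(w')}\to K^{(w+w')}$ which lift
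the product of $K(F)$ and induce the cup product on the layers. For $m$ invertible
in $F$, the theorem of Rost and Voevodsky \cite{voevodsky} gives
\begin{equation}\label{bl}
H^i(F,\Z/m(w))=\begin{cases}H^i_{\rm et}(F,\mu_m^{\otimes w})& i\leq w,\\
0& i>w.\end{cases}
\end{equation}

\begin{proposition}\label{torsion}
Let $F$ be a finitely generated field with $\cd_\ell F(\sqrt{-1})\leq c$ for all
primes $\ell\neq\chr F$. If $x\in K_*(F)$ is torsion and
$y_1,\dots,y_{c+5}\in K_*(F)$ have positive degree, then $xy_1\cdots y_{c+5}=0$.
\end{proposition}

\begin{proof}
In characteristic $p$ the groups $K_*(F)$ have no $p$-torsion \cite{gl}. So we may
assume that $x$ is killed by $m=\ell^r$, with $\ell\neq\chr F$ and $r\geq2$. Then $x$
is the Bockstein of a class $\tilde x\in K_*(F;\Z/m)$, and it suffices to show that
$\tilde xy_1\cdots y_{c+5}=0$.

Put $W^w=K^{(w)}/m$. We say that $u\in K_j(F;\Z/m)$ has \emph{level} at least $i$ if
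it comes from $\pi_jW^w$ for some $w$ with $2w-j\geq i$. Since $m\neq2$, the Moore
spectrum modulo $m$ has a unital multiplication, and so levels add under products.
By \eqref{bl} the layers have no cohomology in negative degrees. Hence every class
has level at least $0$.

The reduction of a class $y\in K_j(F)$ with $j>0$ has level at least $1$. For odd $j$
this holds by parity. For $j=2w$, the only obstruction to lifting it to $W^{w+1}$ is
its image in
$$\pi_j(W^0/W^{w+1})=H^0_{\rm et}(F,\mu_m^{\otimes w}).$$
These images are compatible as $m$ runs through the powers of $\ell$, so they come
from $H^0(F,\Z_\ell(w))$. This group is zero, because $w>0$ and the cyclotomic
character of a finitely generated field has infinite image. We conclude that
$\tilde xy_1\cdots y_{c+5}$ has level at least $c+5$.

It remains to see that such a class vanishes. Let $\rho\in\pi_1K^{(1)}=F^\times$ be the
class of $-1$. We claim that
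\begin{equation}\label{rho}
\rho:H^i(F,\Z/m(w))\to H^{i+1}(F,\Z/m(w+1))
\end{equation}
is bijective for $i>c$. If $i>w$, or $\ell$ is odd, or $\sqrt{-1}\in F$, both sides are
zero. In the remaining case, the fiber of
$\rho:R\Gamma_{\rm et}(F,\Z/2)\to R\Gamma_{\rm et}(F,\Z/2)[1]$ is
$R\Gamma_{\rm et}(F(\sqrt{-1}),\Z/2)$, which lies in degrees at most $c$. By d\'evissage
the same bound holds for the coefficients $\mu_m^{\otimes w}$, and the claim follows
from \eqref{bl}.

Let $C^w$ be the cofiber of $\rho:\Sigma W^w\to W^{w+1}$. For $w'\geq w$, the group
$\pi_{j+1}(C^{w'}/C^{w'+1})$ is built from the cokernel of \eqref{rho} in weight $w'$
and degree $2w'-j$, and from its kernel in degree $2w'-j+1$. Moreover
$\pi_{j+1}C^{w'}=0$ for large $w'$. So if $2w-j>c$, then $\pi_{j+1}C^w=0$, and
$\rho:\pi_jW^w\to\pi_{j+1}W^{w+1}$ is surjective. In other words, for $i\geq c+2$ a class
of level at least $i$ is the product of $\rho$ and a class of level at least $i-1$. A class
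of level at least $c+5$ is therefore a multiple of $\rho^4\in K_4(F)$. But $\rho$ is
the image of the Hopf map $\eta$ under the unit of $K(F)$, and $\eta^4=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nilpotence}]
An integer $N$ as in the statement exists by Proposition \ref{rational}. A product
of $N$ elements of $I(X)$ is then torsion. Every residue field $F$ of $X$ is finitely
generated and satisfies $\cd_\ell F(\sqrt{-1})\leq d+2$, and the elements of $I(X)$ of
degree at most $0$ vanish in $K_*(F)$. By Proposition \ref{torsion}, a product of
$N+d+7$ elements of $I(X)$ vanishes at all residue fields. We conclude with
Lemma \ref{glue}b).
\end{proof}

\begin{corollary}
If $X$ is quasi-compact and quasi-separated, then every element of $KH_j(X)$ with
$j\neq0$ is nilpotent. If $X$ is regular and noetherian, for example the spectrum of
a field, then every element of $K_j(X)$ with $j>0$ is nilpotent.
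\end{corollary}

\begin{proof}
The scheme $X$ is a filtered limit of schemes of finite type over $\Z$ with affine
transition maps \cite[Thm.~C.9]{tt}, and the element comes from one of them.
\end{proof}

\begin{corollary}
If $X$ is smooth and quasi-projective of pure dimension $d$ over a finite field or
a number field, then $\bigoplus_{i,\,n<d}H_i(X,\Z^c(n))_\Q$ is nilpotent under the
intersection product.
\end{corollary}

\begin{proof}
The Chern character is a ring isomorphism from $K_*(X)_\Q$ to the sum of all rational
higher Chow groups \cite{bloch,fs}, and it takes $I(X)_\Q$ to the part of positive
codimension.
\end{proof}

\section{Stability}
We fix a field $\Lambda$ of characteristic different from $2$, and work with complexes
of $\Lambda$-vector spaces which carry a second grading by a \emph{rank} $n\geq0$. The
\emph{stem} of a class of rank $n$ and homological degree $j$ is $j-n$, and we put
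$$\pi_kM=\bigoplus_nH_{n+k}(M_n).$$
We call $M$ \emph{connective} if $\pi_kM=0$ for $k<0$. This defines a $t$-structure
compatible with the tensor product, and truncations refer to it. All algebras are
equal to $\Lambda$ in rank $0$, hence augmented, and all tensor products are derived.

\subsection{Algebras with bounded diagonal}

\begin{lemma}\label{bar}
Let $A$ be a connective $E_\infty$-algebra. Assume that $\pi_0A$ lies in ranks less
than $N$, and that $\pi_s(\Lambda\otimes_A\Lambda)$ lies in ranks at most $2s$ for all $s$.
Then $\pi_kA$ lies in ranks at most
$$t_k=(N+3)k+N-1 .$$
\end{lemma}

\begin{proof}
This is the hypothesis for $k=0$. Let $k\geq1$, and assume the statement for smaller
stems. We tensor the triangle $\tau_{\geq k}A\to A\to\tau_{<k}A$ with $\Lambda$ over $A$.
The middle term becomes $\Lambda$, so that
$$\Lambda\otimes_{\pi_0A}\pi_kA=\pi_k(\Lambda\otimes_A\tau_{\geq k}A)
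\cong\pi_{k+1}(\Lambda\otimes_A\tau_{<k}A),$$
where the tensor product on the left is the ordinary one. Filtering by stem and then
by rank, $\tau_{<k}A$ is a finite extension of modules concentrated in one stem $i<k$
and one rank $n\leq t_i$. Each of these is a sum of shifted copies of the $A$-module
$\Lambda$. Hence the right hand side lies in ranks at most
$$\max_{i<k}\big(t_i+2(k+1-i)\big)=t_{k-1}+4=(N+3)k .$$
By the graded Nakayama lemma, $\pi_kA$ is generated over $\pi_0A$ in these ranks. It
therefore lies in ranks at most $(N+3)k+N-1$.
\end{proof}

Let $P=\bigoplus_nC_*(B\Sigma_n;\Lambda)$ be the free $E_\infty$-algebra on a class $\sigma$
of rank $1$ and degree $0$. For a $P$-module $M$, we write $M/\sigma$ for the cone of
multiplication by $\sigma$.

\begin{lemma}\label{sym}
The module $P/\sigma$ is connective, and $\pi_k(P/\sigma)$ lies in ranks at most $9k+3$.
\end{lemma}

\begin{proof}
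In characteristic zero, $P/\sigma=\Lambda$. In odd characteristic $\ell$, the homology of
$P$ is the free graded-commutative algebra on $\sigma$ and on certain iterated
Dyer--Lashof operations applied to $\sigma$ \cite[I.4]{clm}. Each generator other than
$\sigma$ has the form $\beta^\epsilon Q^sx$, where $x$ is a generator, $\epsilon\in\{0,1\}$
and $2s>\deg x$. Its rank is $\ell$ times the rank of $x$, and its degree is
$$\deg x+2s(\ell-1)-\epsilon\geq\ell\deg x+1 .$$
The generators of rank $\ell$ have degree $2s(\ell-1)-\epsilon$ with $s\geq1$. It follows
that the degree of every generator other than $\sigma$ is at least $10/9$ times its
rank, except for $\beta Q^1\sigma$ when $\ell=3$. This class has rank $3$ and degree $3$,
and its square is zero. As $H_*(P/\sigma)$ is spanned by the monomials not involving
$\sigma$, the lemma follows.
\end{proof}

\subsection{General linear groups}
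For an infinite field $F$, block sum makes $R=\bigoplus_nC_*(B\GL_n(F);\Lambda)$ an
$E_\infty$-algebra. The class of a point in $B\GL_1(F)$ defines a map $P\to R$, and
$$H_j((R/\sigma)_n)=H_j(\GL_n(F),\GL_{n-1}(F);\Lambda).$$
Galatius, Kupers and Randal-Williams \cite{gkrw} prove that the $E_\infty$-homology
of $R$ vanishes in rank $n$ and degree $j<2n-2$. In rank $1$ it is the homology of
$F^\times$. By the existence of minimal cell structures \cite[Thm.~11.21]{cellular},
this gives the following statement:
\begin{equation}\label{cells}
\text{$R$ is built from $P$ by attaching $E_\infty$-cells of rank $n\geq1$ and
degree $j\geq\max(1,2n-2)$.}
\end{equation}

\begin{theorem}\label{stability}
Let $F$ be an infinite field, and assume that $K_N^M(F)\otimes\Lambda=0$ for some
$N\geq6$. Then $H_j(\GL_n(F),\GL_{n-1}(F);\Lambda)=0$ for $j\leq\frac{N+4}{N+3}\,n-1$.
\end{theorem}

\begin{proof}
Suppose that an $E_\infty$-algebra is built from $\Lambda$ by cells with
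$j\geq\lambda n$. Then its homology also satisfies $j\geq\lambda n$. Indeed, the
associated graded of the cell filtration is the free algebra on the cells, which is
a sum of homotopy orbits of tensor powers.

The algebra $A=R\otimes_P\Lambda$ is built from $\Lambda$ by the cells in \eqref{cells}. They
satisfy $j\geq n$, so $A$ is connective. The algebra $\Lambda\otimes_A\Lambda$ is the suspension
of $A$ among augmented $E_\infty$-algebras, and it has a cell $(n,j+1)$ for each cell
$(n,j)$ of $A$. Since $j+1\geq3n/2$, the group $\pi_s(\Lambda\otimes_A\Lambda)$ lies in ranks at
most $2s$.

We filter the $P$-module $P/\sigma$ by rank. On the graded pieces, $P$ acts through its
augmentation. Hence $R/\sigma=R\otimes_PP/\sigma$ has a filtration, finite in each rank,
with graded pieces
\begin{equation}\label{pieces}
A\otimes(P/\sigma)_n,\qquad n\geq0 .
\end{equation}
The piece $n=0$ is the quotient $R/\sigma\to A$. By Lemma \ref{sym} the fiber of this
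map is connective, so that $\pi_0(R/\sigma)\to\pi_0A$ is surjective. By \eqref{ns}, the
source is $K_*^M(F)\otimes\Lambda$, which vanishes in ranks at least $N$. Thus
Lemma \ref{bar} applies to $A$.

Now \eqref{pieces}, Lemma \ref{sym} and the inequality $N+3\geq9$ show that $R/\sigma$ is
connective, and that $\pi_k(R/\sigma)$ lies in ranks at most $(N+3)k+N+2$. So the homology
in rank $n$ and degree $j$ vanishes whenever $n\geq(N+3)(j-n+1)$, which is the stated
range.
\end{proof}

\begin{corollary}\label{integral}
If $K_N^M(F)\otimes\Q=0$ and $K_N^M(F)/\ell=0$ for all odd primes $\ell$, where $N\geq6$, then
$H_j(\GL_n(F),\GL_{n-1}(F);\Z[\frac12])=0$ for $j\leq\frac{N+4}{N+3}\,n-2$.
\end{corollary}

\begin{proof}
The group is torsion by Theorem \ref{stability} for $\Lambda=\Q$. It has no $\ell$-torsion,
since the homology with $\F_\ell$-coefficients vanishes in degree $j+1$.
\end{proof}

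\section{Applications}
\subsection{Fields of positive characteristic}
To verify the hypothesis of Corollary \ref{integral} we play finite generation against
divisibility, as Bass and Tate \cite{bt} do for global fields.

\begin{lemma}\label{chevalley}
If $F$ has transcendence degree at most $d$ over $\F_p$, then $K_N^M(F)_\Q=0$ for
$N=2\cdot3^d+1$.
\end{lemma}

\begin{proof}
We may assume that $F=\F_p(y_1,\dots,y_s)$. Let $V_m\subset F$ be the $\F_p$-span of the
monomials of degree at most $m$ in the $y_i$. For large $m$, its dimension is a
polynomial in $m$ of degree at most $d$, and hence $N\dim V_m>2\dim V_{3m}$. Let
$M_m\subseteq K_N^M(F)_\Q$ be the subgroup generated by the finitely many symbols with
entries in $V_m-\{0\}$. The union of the $M_m$ spans $K_N^M(F)_\Q$, so it suffices to
show that $M_m=0$ for large $m$.

Let $a_1,\dots,a_N\in V_m-\{0\}$. The equation $\sum a_ix_i^2=0$ for $x_i\in V_m$ is a system
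of $\dim V_{3m}$ quadratic forms over $\F_p$ in $N\dim V_m$ variables. By Chevalley's
theorem it has a non-trivial solution. Put $z_i=a_ix_i^2$ if $x_i\neq0$, and $z_i=a_i$
otherwise. A symbol whose entries have sum zero vanishes \cite[Lemma 1.3]{milnor}, so
$\{z_1,\dots,z_N\}=0$. Expanding this symbol gives $\{a_1,\dots,a_N\}\in2M_m$. Thus
$M_m=2M_m$, and $M_m$ is zero because it is finitely generated and torsion free.
\end{proof}

\begin{theorem}
If $F$ has transcendence degree $d\geq1$ over $\F_p$, then
$$H_j(\GL_n(F),\GL_{n-1}(F);\Z[\tfrac12])=0\qquad\text{for }
j\leq\Big(1+\frac1{2\cdot3^d+4}\Big)n-2 .$$
\end{theorem}

\begin{proof}
Let $N=2\cdot3^d+1\geq7$. For $\ell\neq p$ we have $\cd_\ell F\leq d+1<N$, so $K_N^M(F)/\ell=0$ by
\eqref{bl}. The group $K_N^M(F)/p$ embeds into $\Omega_F^N=0$ by the theorem of Bloch, Kato
and Gabber \cite{bk}. Now apply Lemma \ref{chevalley} and Corollary \ref{integral}.
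\end{proof}

\subsection{Fields of characteristic zero}

\begin{theorem}
Let $F$ be a field of characteristic zero.

a) If $\ell$ is odd and $\cd_\ell F$ is finite, then \eqref{slope} holds for $\Lambda=\F_\ell$ and
$N=\max(6,\cd_\ell F+1)$. If $F$ has transcendence degree $d$ over $\Q$, one can take
$N=\max(6,d+3)$ for all odd $\ell$.

b) Let $k$ be a number field, and let $F$ be an intermediate field of a Galois extension
$E/k(t)$ of finite degree $e\geq2$. Then
$H_j(\GL_n(F),\GL_{n-1}(F);\Z[\frac12])=0$ for $j\leq\big(1+\frac1{3e+3}\big)n-2$.
\end{theorem}

\begin{proof}
a) This follows from \eqref{bl} and Theorem \ref{stability}, since $\cd_\ell F\leq d+2$ for
odd $\ell$ in transcendence degree $d$.

b) The groups $K_2^M$ and $K_3^M$ of a number field are torsion \cite{bt,borel}, so
$K_3^M(k(t))_\Q=0$ by Milnor's exact sequence \cite[Thm.~2.3]{milnor}. The sum of the
conjugates of an element of $K_*^M(E)$ is the image of its norm. By Lemma \ref{benson},
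$K_e^M(E)_\Q$ lies in the ideal generated by $K_{>0}^M(k(t))_\Q$, and hence
$K_{3e}^M(E)_\Q=0$. The norm shows that $K_{3e}^M(F)_\Q$ injects into this group. As
$\cd_\ell F\leq3$ for odd $\ell$, Corollary \ref{integral} applies with $N=3e$.
\end{proof}

\end{document}
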